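\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\srk}{\operatorname{srk}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\row}{\operatorname{Row}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\title[Intersecting families of invertible matrices]{On the complete intersection problem for finite general linear groups}
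\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subset of $\GL_n(\F_q)$ is $t$-intersecting if any two of its elements agree on a $t$-dimensional subspace. The largest such subsets were previously known for $n\ge Ct$, where $C$ is a large constant. We determine them for every $t$ and every $n$ when $q\ge3$, and for every $t$ and every $n\ge 51$ when $q=2$. They are the cosets of pointwise stabilizers of $t$-dimensional subspaces and their transposes, except when $q=2$ and $t=n-2$, where they are the balls of radius one for the rank metric. For $t\le n/2$ the proof rests on a regularization map for class functions, modelled on the one in Zelingher's regularized Godement--Jacquet functional equation.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Intersection theorems are a central topic of extremal combinatorics. Erd\H{o}s--Ko--Rado~\cite{EKR} proved that, for large $n$, a largest family of $k$-subsets of an $n$-set with pairwise intersections of size at least $t$ consists of all $k$-subsets containing $t$ given points. For small $n$ other families are larger, and the answer for all parameters is the complete intersection theorem of Ahlswede--Khachatrian~\cite{AK}. The analogous problem for subspaces was solved by Frankl--Wilson~\cite{FW} and Tanaka~\cite{Tanaka}. For permutations, Ellis--Friedgut--Pilpel~\cite{EFP} treated fixed $t$ and large $n$, and Keller--Kupavskii--Lifshitz--Sheinfeld~\cite{KKLS} recently proved a complete intersection theorem for all sufficiently large symmetric groups.

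The same question can be asked for invertible matrices over a finite field $\F$ with $q$ elements. Let $1\le t\le n$ and put $d=n-t$. A set $Y\subset\GL_n(\F)$ is \emph{$t$-intersecting} if $\rk(x-y)\le d$ for all $x,y\in Y$. The basic examples are
\[
\{g\in\GL_n(\F)\mid U\subset\ker(g-x)\}\qquad\text{and}\qquad\{g\in\GL_n(\F)\mid \im(g-x)\subset W\},
\]
where $x\in\GL_n(\F)$, $\dim U=t$ and $\dim W=d$. We call sets of either kind \emph{$t$-stars}. Each has
\[
M_{n,t}=\prod_{i=t}^{n-1}\left(q^n-q^i\right)
\]
elements.

For $t=1$ the bound $|Y|\le M_{n,1}$ follows by considering the cosets of a Singer cycle; see~\cite{Ahanjideh} for the extremal families when $n=2$, and~\cite{Spiga} for the projective version, which covers $q=2$. For fixed $t$ and large $n$, the bound $|Y|\le M_{n,t}$ was proved independently by Ernst--Schmidt~\cite{ES} and by Ellis--Kindler--Lifshitz~\cite{EKL}, and the latter showed that only $t$-stars attain it. The best range so far is $n\ge Ct$ for an absolute constant $C$, due to Kelman--Lindzey--Sheinfeld~\cite{KLS}. The papers~\cite{EKL,KLS} also treat the more general problem of forbidding a single value of $\rk(x-y)$, which we do not consider.

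In this work we remove the restriction on $t$. The following two theorems are obtained by combining Theorems~\ref{thm:small-t}, \ref{thm:large-t} and~\ref{thm:binary}; see Section~\ref{subsec:conclusion}.

\begin{theorem}\label{thm:main}
Let $q\ge3$ and $1\le t\le n$. Every $t$-intersecting set $Y\subset\GL_n(\F)$ satisfies $|Y|\le M_{n,t}$, with equality if and only if $Y$ is a $t$-star.
\end{theorem}

This statement is false for $q=2$. The identity and the transvections form an $(n-2)$-intersecting set, which is larger than $M_{n,n-2}$ when $n\ge4$. For large $n$ this is the only exception.

\begin{theorem}\label{thm:main-two}
Let $q=2$ and let $Y\subset\GL_n(\F)$ be $t$-intersecting, where $1\le t\le n$.
\begin{enumerate}
\item Suppose that $t\le n-8$, or that $n\ge51$ and $t\ne n-2$. Then $|Y|\le M_{n,t}$, with equality if and only if $Y$ is a $t$-star.
\item Suppose that $t=n-2$ and $n\ge18$. Then $|Y|\le 1+(2^n-1)(2^{n-1}-1)$, with equality if and only if $Y=\{g\in\GL_n(\F)\mid\rk(g-z)\le1\}$ for some $z\in\GL_n(\F)$.
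\end{enumerate}
\end{theorem}

Our proofs leave finitely many triples $(q,n,t)$ undecided. All of them have $q=2$, $n\le50$ and $2\le n-t\le7$.

The idea behind the case $t\le n/2$ comes from Zelingher's work~\cite{Zelingher} on the Godement--Jacquet functional equation. He replaces a function on $\Mat_n(\F)$ by an explicit \emph{regularization}, which vanishes on the singular matrices and has the same Fourier transform on the invertible ones. His formula is built from the unit of the ideal of singular matrices, which was discovered by Kov\'acs~\cite{Kovacs} and computed by Harman--Snowden--Zelingher~\cite{HSZ}. We carry out such a regularization on the group. The singular matrices are replaced by a rank ball around the identity, and rank on the Fourier side is replaced by the strict tensor co-rank of Gurevich--Howe~\cite{GH}. The following is a restatement of Theorem~\ref{thm:regularization}.

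\begin{theorem}
Let $t\le d$ and $d\ge2$. Let $F$ be a class function on $\GL_n(\F)$ whose sum over the pointwise stabilizer of a $t$-dimensional subspace is zero. If $t=d$, assume the same for the setwise stabilizer. Then there is an explicit class function $F^{\reg}$ such that
\begin{itemize}
\item $F^{\reg}(g)=0$ whenever $\rk(g-I)\le d$;
\item $\ip{F^{\reg}}{\pi}=\ip{F}{\pi}$ for every irreducible character $\pi$ of strict tensor co-rank $\ge d$.
\end{itemize}
\end{theorem}

Regularization turns an approximate solution of Delsarte's linear program~\cite{Delsarte73} into an exact one. Exact solutions were also the goal in~\cite{Wilson,EFP,ES}, and our use of elements with a large irreducible block has its precedent in~\cite{EFP,ES}. What we gain from a closed formula is positivity down to $n=2t$. To classify the extremal families we combine the formula for Kov\'acs' unit with a convexity argument of the kind used in~\cite{BGKM,Tanaka}. For $t>n/2$ we use instead the Fourier transform on $\Mat_n(\F)$, as in~\cite{Delsarte78}, together with a count of pairs at distance one. The case of $q=2$ and $d\le5$ is treated in Appendix~\ref{sec:binary}.

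\section{Regularization of class functions}

Write $G_m=\GL_m(\F)$, $G=G_n$ and $\cB=\{g\in G\mid\rk(g-I)\le d\}$. The \emph{distance} between two matrices is the rank of their difference, and $\row A$ is the row space of $A$. We set $\tau=q^{-1}$, $[m]_q=\frac{q^m-1}{q-1}$ and
\[
\gamma_m=\prod_{i=1}^m(1-\tau^i),\qquad \eps_m=\prod_{i=1}^m\frac{1}{q^i-1}=\frac{\tau^{\binom{m+1}{2}}}{\gamma_m},\qquad\gamma=\lim_{m\to\infty}\gamma_m.
\]
We have $\gamma>0.288$, and $\gamma>0.56$ if $q\ge3$. With $\mu(a)=(-1)^aq^{\binom a2}$, the $q$-binomial theorem and Euler's identity read
\begin{equation}\label{eq:q-binomial}
\omega_j(y):=\prod_{i=0}^{j-1}(1-q^iy)=\sum_{a=0}^j\mu(a)\binom ja_qy^a,\qquad \prod_{i\ge1}\frac1{1-\tau^iy}=\sum_{m\ge0}\frac{\tau^m}{\gamma_m}y^m.
\end{equation}

\subsection{The ring of class functions}
We recall some standard facts, for which we refer to~\cite{Zelevinsky} and~\cite[Chapters I and IV]{Macdonald}.

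\subsubsection{Parabolic induction}
Let $R_m$ be the space of complex class functions on $G_m$, with its usual inner product. Parabolic induction
\begin{equation}\label{eq:induction}
(f_1f_2)(g)=\sum_{\substack{gU=U\\ \dim U=m_1}}f_1(g|_U)\,f_2\left(g_{\F^{m_1+m_2}/U}\right),\qquad f_i\in R_{m_i},
\end{equation}
makes $R=\bigoplus_mR_m$ a commutative ring. Juxtaposition of class functions always denotes this product. Together with the adjoint comultiplication, $R$ is a Hopf algebra. We write $f^\perp$ for the adjoint of multiplication by $f$.

A sequence $u_m\in R_m$ with $u_0=1$ is \emph{group-like} if $f^\perp u_m=\ip{u_k}{f}u_{m-k}$ for all $k\le m$ and $f\in R_k$. Two examples are the trivial characters $h_m$ and the normalized delta functions $\Delta_m=q^{\binom m2}\delta_{I_m}$. By the Hopf property, the convolution of two group-like sequences is group-like, and
\begin{equation}\label{eq:leibniz}
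h_m^\perp(f_1f_2)=\sum_{i=0}^m\left(h_i^\perp f_1\right)\left(h_{m-i}^\perp f_2\right).
\end{equation}
For $f\in R_m$ put $w(f)=\ip{f}{\Delta_m}=\eps_mf(I_m)$. Then $w$ is a ring homomorphism, and it is positive on irreducible characters.

\subsubsection{Irreducible characters}
The $h_m$ generate a copy of the ring of symmetric functions, in which they are the complete symmetric functions. Its Schur functions $s_\lambda$ are the unipotent characters, and we write $e_m$ and $p_m$ for its elementary symmetric functions and power sums. Every irreducible character is uniquely of the form $\pi=s_\lambda\pi_0$, where $\pi_0$ is irreducible and does not have $h_1$ in its cuspidal support. For a symmetric function $u$ we have $u^\perp\pi=(u^\perp s_\lambda)\pi_0$. Since $w(h_m)=\eps_m=e_m(\tau,\tau^2,\dots)$, we have
\begin{equation}\label{eq:w}
w(s_\lambda)=s_{\lambda'}(\tau,\tau^2,\dots),\qquad\sum_{m\ge0}w(e_m)=\gamma^{-1},
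\end{equation}
where $\lambda'$ is the conjugate partition.

We call $\lambda_1$ the \emph{co-rank} of $\pi$. The permutation character of $G$ on linearly independent $t$-tuples is a multiple of $\Delta_th_d$. By Pieri's rule its constituents are exactly the characters of co-rank $\ge d$. Hence $\lambda_1$ is the strict tensor co-rank of~\cite{GH} and~\cite[Appendix A]{Zelingher}.

A function on $G$ has \emph{degree $\le t$} if it is a sum of functions each of which depends only on the restriction of $g$ to one $t$-dimensional subspace. These functions form the span of the matrix coefficients of the permutation representation above. Equivalently, they form the span of the matrix coefficients of the irreducible representations of co-rank $\ge d$.

\subsection{Two families of class functions}
Define
\[
E_m(y)=\sum_{a=0}^m(-y)^a\Delta_ah_{m-a}=\sum_{a=0}^m\mu(a)y^a\delta_{I_a}h_{m-a}.
\]
This sequence is group-like. By \eqref{eq:q-binomial} and \eqref{eq:induction}, its value at $g$ is $\omega_j(y)$, where $j=\dim\ker(g-I)$. Thus for an integer $k\ge0$ the function $E_m(\tau^k)$ takes values in $[0,1]$, vanishes where $j>k$, and is non-decreasing in $k$. Its mean value is
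\begin{equation}\label{eq:xi}
\xi_{k,m}=\ip{E_m(\tau^k)}{h_m}=\sum_{a=0}^m(-\tau^k)^a\eps_a.
\end{equation}
This is an alternating sum with non-increasing terms. For $m\ge2$ it follows that $\xi_{k,m}\ge\xi_{0,m}\ge\xi_{0,3}$. The last number is $2/7$ if $q=2$, and exceeds $0.56$ if $q\ge3$.

For each $m\ge2$ fix an irreducible cuspidal character $C_m$ of $G_m$, so that $w(C_m)=(q^m-1)^{-1}$. Put
\[
P_m=p_m+(-1)^mC_m.
\]
The functions $p_m$ and $(-1)^{m-1}C_m$ are Deligne--Lusztig characters of the torus $\F_{q^m}^\times$. By the character formula~\cite{Green,DL}, both vanish at $g$ unless the characteristic polynomial of $g$ is a power of an irreducible polynomial. At a unipotent element with $j$ Jordan blocks, both equal $\prod_{i=1}^{j-1}(1-q^i)$. Therefore $P_m$ vanishes at every element having the eigenvalue $1$. We also have
\begin{equation}\label{eq:primitive}
h_k^\perp P_m=0\quad(0<k<m),\qquad h_m^\perp P_m=1.
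\end{equation}

\subsection{The regularization map}
Assume that $1\le t\le d$ and $d\ge2$. For $F\in R_n$ and $0\le j\le t$ set
\begin{equation}\label{eq:reg}
F_j=h_{n-j}^\perp F,\qquad\phi_j=\sum_{i=0}^{t-j}(-1)^ie_i^\perp F_{j+i},\qquad F^{\reg}=\sum_{j=0}^t\phi_jP_{n-j}.
\end{equation}

\begin{theorem}\label{thm:regularization}
Suppose that $\ip{F}{\Delta_th_d}=0$. If $t=d$, suppose also that $\ip{F}{h_th_d}=0$. Then
\begin{enumerate}
\item $F^{\reg}$ vanishes on $\cB$.
\item $\ip{F^{\reg}}{\pi}=\ip F\pi$ for every irreducible character $\pi$ of co-rank $\ge d$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $g\in\cB$ and compute $(\phi_jP_{n-j})(g)$ by \eqref{eq:induction}. A subspace $U$ can contribute only if $g-I$ is invertible on $\F^n/U$, and then $\ker(g-I)\subset U$. This forces $j=t$ and $g|_U=I$. But $\eps_t\phi_t(I_t)=w(F_t)=\ip F{\Delta_th_d}=0$.

(2) Let $l\le t$. By \eqref{eq:leibniz} and \eqref{eq:primitive},
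\[
h_{n-l}^\perp(\phi_jP_{n-j})=h_{j-l}^\perp\phi_j+\left(h_{n-l}^\perp\phi_j\right)P_{n-j},
\]
where $h_i=0$ for $i<0$. The second term vanishes for degree reasons unless $j=l=t=d$, and in that case it is $\ip F{h_th_d}P_d=0$. Since $\sum_i(-1)^ie_ih_{m-i}=0$ for $m>0$, summing over $j$ gives $h_{n-l}^\perp F^{\reg}=F_l$. So $F-F^{\reg}$ is orthogonal to the ideal generated by the $h_m$ with $m\ge d$. Expanding the Jacobi--Trudi determinant along its first row shows that $\pi$ lies in this ideal.
\end{proof}

\begin{corollary}\label{cor:uniqueness}
A class function $\Psi$ of degree $\le t$ that is supported on $\cB$ is a multiple of $\Delta_th_d$.
\end{corollary}
\begin{proof}
It suffices to show that every $F\in R_n$ orthogonal to $\Delta_th_d$ is orthogonal to $\Psi$. The function $E_n(1)$ vanishes on $\cB$, so it is orthogonal to both. If $t=d$, then $\ip{E_n(1)}{h_th_d}=\xi_{0,d}^2\ne0$, and we may subtract a multiple of $E_n(1)$ from $F$ to arrange that $\ip F{h_th_d}=0$. Theorem~\ref{thm:regularization} now gives $\ip F\Psi=\ip{F^{\reg}}\Psi=0$.
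\end{proof}

\section{Results for intersecting families}

We will often use the following fact: if $u\notin\im A$ is a column and $v\notin\row A$ is a row, then $\rk(A+uv)=\rk A+1$. Note also that $M_{n,t}=\gamma_dq^{nd}$.

\subsection{Intersection theorem I: the range $t\le n/2$}
Throughout this subsection we assume that
\begin{equation}\label{eq:range-one}
1\le t\le d,\qquad\text{and either}\quad q\ge3,\ d\ge2\quad\text{or}\quad q=2,\ d\ge8.
\end{equation}

\subsubsection{A test function}
Let $c=\eps_dq^{\binom t2}=q^{\binom n2}/M_{n,t}$. The Lagrange weights for evaluating at $0$ from the nodes $1,\tau,\dots,\tau^{t-1}$ are $\ell_k=(-1)^{t-1-k}\eps_{t-1-k}/\gamma_k$. As a polynomial in $y$, $E_j(y)$ has degree $j$, leading coefficient $(-1)^j\Delta_j$ and constant term $h_j$. Hence
\begin{equation}\label{eq:lagrange}
\sum_{k=0}^{t-1}\ell_kE_j(\tau^k)=\begin{cases}h_j&\text{if }j<t,\\ h_t-\tau^{\binom t2}\Delta_t&\text{if }j=t.\end{cases}
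\end{equation}
We will regularize the function
\[
F=\Delta_n-ch_n+c\sum_{k=0}^{t-1}\frac{\ell_k}{\xi_{k,d}}E_n(\tau^k).
\]
All the sequences involved are group-like. So \eqref{eq:lagrange} gives $F_t=0$ and
\begin{equation}\label{eq:Fj}
F_j=\eps_{n-j}\Delta_j+c\sum_{k=0}^{t-1}\ell_k\frac{\xi_{k,n-j}-\xi_{k,d}}{\xi_{k,d}}E_j(\tau^k)\qquad(j<t).
\end{equation}
Since $F_t=0$, the hypotheses of Theorem~\ref{thm:regularization} hold. Define
\[
f=F-F^{\reg}+ch_n.
\]
The functions $E_n(\tau^k)$ with $k<t$ vanish on $\cB$. Therefore
\begin{equation}\label{eq:f}
f|_{\cB}=\Delta_n|_{\cB},\qquad\ip f{h_n}=c,\qquad\ip f\pi=0\ \text{ if $\pi\ne h_n$ has co-rank $\ge d$}.
\end{equation}
For the estimates below, note that
\begin{equation}\label{eq:b}
\frac{c\,\ell_k}{\xi_{k,d}}(-\tau^k)^t=(-1)^{k+1}\eps_db_k,\qquad\text{where}\quad b_k=\frac{\eps_k}{\gamma_{t-1-k}\,\xi_{k,d}}.
\end{equation}
The sequence $b_k$ is non-increasing, and $b_k\le\eps_kb_0$.

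\subsubsection{Positivity}
To control the remaining Fourier coefficients of $f$ we need two bounds on ratios of character degrees.

\begin{lemma}\label{lem:ratios}
Let $\pi=s_\lambda\pi_0$ be an irreducible character of $G$ with $\lambda_1<d$.
\begin{enumerate}
\item For every $i$ we have $0\le w(h_i^\perp\pi)/w(\pi)\le e_i(q,q^2,\dots,q^{d-1})$.
\item If $n/2<m\le n$, then $P_m^\perp\pi$ is either $0$ or $\pm\sigma$, where $\sigma$ is irreducible and
\[
w(\sigma)/w(\pi)\le\gamma_{d-2}^{-2}\,q^{\binom{d-1}2+n}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $N=d-1$ and $\mathbf x=(\tau,\dots,\tau^N)$. By \eqref{eq:w} and the hook-content formula, $s_{\lambda'}(\mathbf x)=w(s_\lambda)\prod_{(i,j)\in\lambda}(1-\tau^{N+i-j})$. All factors of the product lie in $(0,1)$, so
\begin{equation}\label{eq:ratio}
w(s_\nu)/w(s_\lambda)\le s_{\nu'}(\mathbf x)/s_{\lambda'}(\mathbf x)\qquad\text{for }\nu\subset\lambda.
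\end{equation}

(1) We have $h_i^\perp s_\lambda=\sum_\nu s_\nu$, where $\lambda'/\nu'$ runs over the vertical strips of size $i$. By Pieri's rule in $N$ variables, $s_{\lambda'}(\mathbf x)e_i(\mathbf x^{-1})=s_{\lambda'}(\mathbf x)e_{N-i}(\mathbf x)/e_N(\mathbf x)$ equals $\sum_\nu s_{\nu'}(\mathbf x)$ plus non-negative terms. Now apply \eqref{eq:ratio}.

(2) Suppose first that $C_m$ lies in the cuspidal support of $\pi$. As $m>n/2$, we then have $\pi=\sigma C_m$ and $|\lambda|<m$. So $P_m^\perp\pi=\pm\sigma$ and $w(\sigma)/w(\pi)=q^m-1$.

Otherwise $P_m^\perp\pi=(p_m^\perp s_\lambda)\pi_0$. Since $|\lambda|<2m$, the partition $\lambda$ has at most one rim hook of size $m$. By the Murnaghan--Nakayama rule, $p_m^\perp s_\lambda$ is $0$ or $\pm s_\nu$, where $\lambda/\nu$ is this rim hook. With $l_a=\lambda'_a+N-a$ we have
\[
s_{\lambda'}(\mathbf x)=\tau^{\sum_{(i,j)\in\lambda}j}\prod_{1\le a<b\le N}\frac{1-\tau^{l_a-l_b}}{1-\tau^{b-a}}.
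\]
Removing a rim hook changes one element of the set $\{l_1,\dots,l_N\}$. It therefore multiplies the product over $a<b$ by at most $\gamma_{N-1}^{-2}$. The sum of the column indices over the whole rim of $\lambda$ is $\binom{\lambda_1}2+|\lambda|\le\binom{d-1}2+n$. The bound follows from \eqref{eq:ratio}.
\end{proof}

\begin{proposition}\label{prop:positivity}
We have $\ip f\pi>0$ for every irreducible character $\pi$ of co-rank $<d$.
\end{proposition}
\begin{proof}
By construction $f$ is a real linear combination of characters. Put
\[
\rho=\frac{b_0}{q^d-1}\le\frac1{\gamma_{d-1}\,\xi_{0,3}\,(q^d-1)},\qquad\Pi=\prod_{i\ge1}\frac{q^i+1}{q^i-1},\qquad\beta=\sum_{k\ge0}\eps_k\tau^k.
\]
We have $\Pi<2.8$ and $\beta<1.18$ if $q\ge3$, and $\Pi<8.3$ and $\beta<1.6$ if $q=2$.

We begin with $F$. Let $H_i=w(h_i^\perp\pi)/w(\pi)$, which is zero for $i\ge d$. Then $\ip{\Delta_{n-i}h_i}{\pi}=H_iw(\pi)$, and \eqref{eq:b} gives
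\[
\frac{\ip F\pi}{w(\pi)}=1-\eps_d\sum_{r=1}^d(-1)^rH_{d-r}\sum_{k=0}^{t-1}(-1)^kb_k\tau^{kr}.
\]
The inner sum lies in $[0,b_0]$. By Lemma~\ref{lem:ratios}(1), the sum of $H_{d-r}$ over even $r$ is at most
\[
\frac12\left(\prod_{i=1}^{d-1}(q^i+1)-\prod_{i=1}^{d-1}(q^i-1)\right)\le\frac{\Pi-1}{2\eps_{d-1}}.
\]
Thus $\ip F\pi\ge(1-\kappa_1)w(\pi)$, where $\kappa_1=\rho(\Pi-1)/2$.

We turn to $F^{\reg}$. For $\phi\in R_j$ let $\|\phi\|$ be the maximum of $|\ip\phi\sigma|/w(\sigma)$ over the irreducible characters $\sigma$ of $G_j$. Then $\|\Delta_j\|=1$, and $\|E_j(\tau^k)\|\le\eps_j^{-1}$ because $|E_j(\tau^k)|\le1$ pointwise. Also $\|e_i^\perp\phi\|\le w(e_i)\|\phi\|$, because $e_i\sigma$ is a character. For $j<t$, \eqref{eq:xi} gives $|\xi_{k,n-j}-\xi_{k,d}|\le\tau^{k(d+1)}\eps_{d+1}$. Using \eqref{eq:Fj}, \eqref{eq:b} and $d+1-t\ge1$ we get
\[
\|F_j\|\le\eps_{n-j}+\beta b_0\,\eps_{d+1}\eps_d/\eps_j.
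\]
In the range \eqref{eq:range-one} we have $\sum_{m>d}\eps_m\le1.02\,\eps_{d+1}$ and $\sum_{j<d}\eps_j^{-1}\le1.5\,\eps_{d-1}^{-1}$. By \eqref{eq:w} and \eqref{eq:reg} it follows that
\[
\sum_{j<t}\|\phi_j\|\le\gamma^{-1}\sum_{j<t}\|F_j\|\le\gamma^{-1}(1.02+1.5\beta\rho)\,\eps_{d+1}.
\]
Since $\phi_t=0$, only the $P_m$ with $m>d\ge n/2$ occur in $F^{\reg}$. Moreover $\binom{d+2}2-\binom{d-1}2-n=3d-n\ge d$. Lemma~\ref{lem:ratios}(2) therefore yields $|\ip{F^{\reg}}\pi|\le\kappa_2w(\pi)$, where
\[
\kappa_2=\frac{1.02+1.5\beta\rho}{q^d\,\gamma^2\,\gamma_{d-2}^2}.
\]
Substituting the constants gives the following upper bounds.
\[
\begin{array}{c|ccc}
&\rho&\kappa_1&\kappa_2\\ \hline
q\ge3,\ d=2&0.335&0.302&0.572\\
q\ge3,\ d\ge3&0.123&0.111&0.467\\
q=2,\ d\ge8&0.048&0.176&0.645
\end{array}
\]
In each case $\ip f\pi\ge(1-\kappa_1-\kappa_2)w(\pi)>0$.
\end{proof}

\begin{corollary}\label{cor:bound}
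If $Y\subset G$ is $t$-intersecting, then $|Y|\le M_{n,t}$. If equality holds, then the indicator function $1_Y$ has degree $\le t$.
\end{corollary}
\begin{proof}
Let $\varrho_\pi$ be a unitary representation with character $\pi$. Since $x^{-1}y\in\cB$ for $x,y\in Y$, \eqref{eq:f} and Proposition~\ref{prop:positivity} give
\[
q^{\binom n2}|Y|=\sum_{x,y\in Y}f(x^{-1}y)=\sum_\pi\ip f\pi\Big\|\sum_{y\in Y}\varrho_\pi(y)\Big\|_{\mathrm{HS}}^2\ge c|Y|^2.
\]
In the case of equality, $\sum_{y\in Y}\varrho_\pi(y)=0$ for all $\pi$ of co-rank $<d$. This set of characters is closed under complex conjugation, so $1_Y$ has degree $\le t$.
\end{proof}

\subsubsection{Functions supported near the identity}
A matrix $m\in\Mat_k(\F)$ is \emph{semi-idempotent} if its powers are eventually constant, and $\srk m$ denotes the rank of their eventual value. The formula of~\cite[Theorem 4.1]{HSZ} for Kov\'acs' unit implies that in the monoid algebra $\mathbb C[\Mat_k(\F)]$
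\begin{equation}\label{eq:kovacs}
\sum_{m\text{ semi-idempotent}}\mu(\srk m)\,[mX]=0\qquad\text{for every singular }X.
\end{equation}

\begin{lemma}\label{lem:local}
Let $k>t$ and let $\Psi$ be a function of degree $\le t$ on $G_k$.
\begin{enumerate}
\item If $\Psi$ is supported on $\{I\}$, then $\Psi=0$.
\item If $\Psi\ge0$ and $\Psi$ is supported on $\{g\mid\rk(g-I)=1\}$, then $\Psi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pointwise stabilizer of a proper subspace contains the unipotent radical of a proper parabolic subgroup. By cuspidality it follows that $\sum_g\Psi(g)C_k(g)=0$, which proves (1).

Among the elements with $\rk(g-I)=1$, the character $C_k$ is negative at the transvections and zero at the others. So in (2) the function $\Psi$ vanishes at the transvections. Let $\zeta\in\F\setminus\{0,1\}$. For semi-idempotent $m$ the matrix $I+(\zeta-1)m$ is invertible. Its restriction to a subspace depends only on $mX$, where $X$ is a projection onto that subspace. Hence \eqref{eq:kovacs} gives
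\[
\sum_{m\text{ semi-idempotent}}\mu(\srk m)\,\Psi\left(I+(\zeta-1)m\right)=0.
\]
Only the idempotents of rank one can contribute, and they all have coefficient $-1$. Thus $\Psi$ vanishes at the elements with $\rk(g-I)=1$ and $\det g=\zeta$.
\end{proof}

We will apply this lemma on cosets of the following subgroups.

\begin{lemma}\label{lem:subgroup}
Let $x,z\in G$ and suppose that $r=\rk(z-x)\le n-2$. There is a decomposition $\F^n=S\oplus K$ with $\dim K=r$ such that $L=\GL(S)\times\{\mathrm{id}_K\}$ satisfies
\[
\rk(zl-x)=r+\rk(l-I)\qquad(l\in L).
\]
If $y\in G$ satisfies $\rk(y-z)=1$ and $\rk(y-x)=r+1$, we may arrange that $y\in zL$.
\end{lemma}
\begin{proof}
We may assume that $z=I$. Put $D=I-x$. Choose a complement $K$ of $\ker D$ and a common complement $S$ of $K$ and $\im D$. Then $D$ and $l-I$ have independent images and independent row spaces, so their ranks add.

For the last assertion write $y=I+uv$, where $u\notin\im D$ and $v\notin\row D$. The space $\ker v\cap\ker D$ has dimension $n-r-1>0$. We may therefore choose for $K$ a complement of it in $\ker v$ that does not contain $u$. Working in $\F^n/\F u$, we may then choose $S$ so that $u\in S$.
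\end{proof}

If $\Psi$ has degree $\le t$ on $G$, then $l\mapsto\Psi(zl)$ has degree $\le t$ on $L\cong G_{n-r}$. Indeed, $zl|_U$ is determined by the restriction of $l$ to the projection of $U$ to $S$.

\subsubsection{The extremal families}

\begin{theorem}\label{thm:small-t}
In the range \eqref{eq:range-one}, every $t$-intersecting set $Y\subset G$ with $|Y|\ge M_{n,t}$ is a $t$-star.
\end{theorem}
\begin{proof}
We may assume that $I\in Y$. By Corollary~\ref{cor:bound}, the indicator functions of $Y$ and of all $t$-stars have degree $\le t$. Averaging over conjugation and applying Corollary~\ref{cor:uniqueness}, we find that
\begin{equation}\label{eq:classes}
|Y\cap\mathcal C|=|\cS\cap\mathcal C|\quad\text{for every conjugacy class $\mathcal C$ and every $t$-star $\cS\ni I$.}
\end{equation}
Let $\cA=\{A\mid I+A\in Y,\ \rk A=d\}$ and $\cA_0=\{A\in\cA\mid\rk A^2=d\}$. Since $G_d$ contains an element without the eigenvalue $1$, \eqref{eq:classes} shows that $\cA_0$ is non-empty.

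\emph{Step 1. If $A\in\cA$, $\rk T=1$, $\rk(A-T)=d-1$ and $I+T\in G$, then $I+T\in Y$.}
Apply Lemma~\ref{lem:subgroup} with $x=I+A$, $z=I+T$ and $y=I$. The function $l\mapsto1_Y(zl)$ on $L\cong G_{t+1}$ is non-zero because $y\in Y$. It is supported on $\{\rk(l-I)\le1\}$ because $x\in Y$. By Lemma~\ref{lem:local}(2) it is non-zero at $I$.

\emph{Step 2. Any $A\in\cA_0$ and $A'\in\cA$ have the same image or the same kernel.}
Suppose not, and choose $p'\in\ker A'\setminus\ker A$. The set $\im A\setminus\im A'$ has at least two elements, and $A$ is injective on $\im A$. So there is a column $p$ with $Ap\notin\im A'$ and $A^2p\ne Ap'$. Consider the three linear forms
\[
v\mapsto vp,\qquad v\mapsto v(I+A)p,\qquad v\mapsto vp'
\]
on $\row A$. They are non-zero, and if $q=2$ their sum is non-zero because $A^2p\ne Ap'$. For every $q$ it follows that their kernels do not cover $\row A$. Choose $v$ outside these kernels with $vp=1$, and put $T=Apv$. Then $A-T=A(I-pv)$ has rank $d-1$, and $\det(I+T)=v(I+A)p\ne0$. By Step~1, $I+T\in Y$. But $Ap\notin\im A'$ and $v\notin\row A'$, so $\rk(A'-T)=d+1$. This is a contradiction.

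\emph{Step 3.} By Step~2, either all elements of $\cA_0$ have the same image, or all have the same kernel. The two cases are treated in the same way, so suppose that the common image is $W$. Let $\cS=\{g\in G\mid\im(g-I)\subset W\}$. By \eqref{eq:classes}, $\cA_0$ contains every $A$ with $I+A\in\cS$ and $\rk A^2=d$. In particular it contains two elements with different kernels. Step~2 now shows that all elements of $\cA$ have image $W$. By \eqref{eq:classes} again, $Y$ and $\cS$ have the same elements at distance $d$ from $I$.

Suppose that $\Psi=1_Y-1_{\cS}$ is non-zero, and choose $z$ in its support with $r=\rk(z-I)$ maximal. Then $r<d$. Apply Lemma~\ref{lem:subgroup} with $x=I$. The function $l\mapsto\Psi(zl)$ on $G_{n-r}$ has support $\{I\}$, which contradicts Lemma~\ref{lem:local}(1). Hence $Y=\cS$.
\end{proof}

\subsection{Intersection theorem II: the range $t>n/2$}
In this range we compare two estimates for the number of pairs at distance one. The Fourier transform shows that a large set has many such pairs. Invertibility shows that a set not contained in a star has few. We assume that $2\le d<n$ and put $\nu=[d]_q\tau^n\le\tau^t$.

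\subsubsection{Fourier transform on $\Mat_n(\F)$}
For a non-empty set $X\subset\Mat_n(\F)$ define
\[
a_i=\frac{|\{(x,y)\in X^2\mid\rk(x-y)=i\}|}{|X|},\qquad\alpha_i=\frac{a_i}{\prod_{l=0}^{i-1}(q^n-q^l)}.
\]

\begin{proposition}\label{prop:distance}
Suppose that all distances in $X$ are at most $d$. Then
\begin{enumerate}
\item $\sum_{i<d}a_i\le\nu q^{nd}$ and $|X|\le\left(\nu+(1-\nu)\alpha_d\right)q^{nd}$.
\item $\alpha_d\le(\alpha_1+1)/[d]_q+\gamma^{-2}\tau^{2d-1}$.
\item If $d=2$ and $q\ge3$, then $\alpha_2\le(\alpha_1+1)/(q+2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\psi$ be a non-trivial additive character of $\F$, and put
\[
\hat a_j=\frac1{q^{n^2}|X|}\sum_{\substack{B\in\Mat_n(\F)\\ \dim\ker B=j}}\Big|\sum_{x\in X}\psi(\operatorname{tr}Bx)\Big|^2.
\]
By Parseval's identity $(\hat a_j)$ is a probability vector. Expanding the square shows that it depends linearly on $(a_i)$. For the space of matrices whose last $n-e$ columns vanish, we have $\alpha_i=\binom ei_q$, and $(\hat a_j)$ is the distribution of the dimension of the kernel of a random $(n-e)\times n$ matrix. For this space, therefore, $\sum_j\hat a_j\binom jk_q=\binom nk_q\tau^{k(n-e)}$.

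For general $X$ there are unique real numbers $c_0,\dots,c_d$ with $\alpha_i=\sum_ec_e\binom ei_q$ for all $i$, and $\sum_ec_e=1$. By linearity and \eqref{eq:q-binomial},
\begin{equation}\label{eq:macwilliams}
\sum_j\hat a_j\,\omega_j(y)=\sum_{e=0}^dc_e\,\omega_n(\tau^{n-e}y).
\end{equation}
Comparing the coefficients of $y$ gives
\begin{equation}\label{eq:first-moment}
\sum_j\hat a_j[j]_q=(1-\tau^n)\left(\alpha_1+\frac1{q-1}\right)\le\alpha_1+1.
\end{equation}

Let $1\le m\le d$ and $S_m=\sum_{e<m}c_e$. Multiply \eqref{eq:macwilliams} by $\Phi_m(y)=\prod_{l=1}^{n-m+1}(1-\tau^ly)^{-1}$. For $e<m$, the function $\Phi_m(y)\omega_n(\tau^{n-e}y)$ is a polynomial of degree $m-1$ with constant term $1$. For $e\ge m$ it vanishes at $1,\tau,\dots,\tau^{m-1}$. We interpolate at these nodes and evaluate at $0$. This gives
\[
S_m=\sum_{j<m}\hat a_j\theta_{j,m},
\]
where $\theta_{j,m}$ is the value at $0$ of the polynomial of degree $<m-j$ that agrees with $\Phi_m$ at $\tau^j,\dots,\tau^{m-1}$. In terms of divided differences,
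\[
1-\theta_{j,m}=\Phi_m[0,\tau^j,\dots,\tau^{m-1}]\prod_{l=j}^{m-1}(-\tau^l).
\]
By \eqref{eq:q-binomial}, the $k$-th Taylor coefficient of $\Phi_m$ lies in $[0,\gamma^{-1}\tau^k]$. So the divided difference is non-negative and at most $\gamma^{-1}\tau^{m-j}\prod_{l=j+1}^{m}(1-\tau^l)^{-1}$. Thus $1-\theta_{j,m}\le0$ if $m-j$ is odd, and in all cases
\begin{equation}\label{eq:theta}
1-\theta_{j,m}\le\gamma^{-2}\tau^{2m-1}.
\end{equation}
The right-hand side is less than $1$ for $m\ge3$. A direct computation gives
\begin{equation}\label{eq:theta-two}
\theta_{0,2}=\left(1-\frac{1-\tau^n}{q-1}\right)\theta_{0,1}.
\end{equation}
Hence all the $\theta_{j,m}$, and so all the $S_m$, are non-negative. By partial summation,
\begin{equation}\label{eq:abel}
\alpha_i=\binom di_q-\sum_{m=1}^dS_m\left(\binom mi_q-\binom{m-1}i_q\right)\le\binom di_q.
\end{equation}
This says that $a_i$ is at most the number of $n\times d$ matrices of rank $i$. The proportion of $n\times d$ matrices of rank $<d$ is at most $\nu$. Since $|X|=\sum_ia_i$ and $\alpha_d\le1$, part (1) follows.

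Next, $\alpha_d=1-S_d=\sum_{j\ge d}\hat a_j+\sum_{j<d}\hat a_j(1-\theta_{j,d})$. So (2) follows from \eqref{eq:first-moment} and \eqref{eq:theta}. In case (3), \eqref{eq:theta-two} gives $S_1\le2S_2$. Then \eqref{eq:abel} gives $\alpha_1=q+1-S_1-qS_2\ge q+1-(q+2)(1-\alpha_2)$, as required.
\end{proof}

\subsubsection{Counting neighbours}
For a $t$-intersecting set $Y\subset G$ and $x\in Y$, let
\[
\cA_x=\{y-x\mid y\in Y,\ \rk(y-x)=d\}.
\]
Suppose that $a+b=d+1$ with $a,b\le d$. The number of matrices of rank $d$ whose image contains a given $a$-dimensional space and whose row space contains a given $b$-dimensional space is
\begin{equation}\label{eq:count}
\binom{n-a}{d-a}_q\binom{n-b}{d-b}_q|G_d|\le\frac{\gamma_d\,q^{nd-t}}{\gamma_{d-a}\gamma_{d-b}}\le\frac{q^{nd-t}}{\gamma_{d-1}}.
\end{equation}

\begin{lemma}\label{lem:neighbours}
Suppose that $Y$ is not contained in a $t$-star, and that $|\cA_x|>q^{nd-t}/\gamma_{d-1}$. Then the number of $y\in Y$ at distance one from $x$ is at most $(q^n-1)D$, where
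\[
D=\left([d-1]_q+1\right)(1-\tau)+\left(2[d]_q-[d-1]_q-1\right)\tau^t.
\]
\end{lemma}
\begin{proof}
Let $W=\bigcap_{A\in\cA_x}\im A$ and $W'=\bigcap_{A\in\cA_x}\row A$, and let $a$ and $b$ be their dimensions. By \eqref{eq:count}, $a+b\le d$.

Suppose that $a=d$, and choose coordinates so that $W$ is spanned by the first $d$ basis vectors. Since $Y$ is not contained in a star, some $z\in Y$ is such that $z-x$ has a non-zero row $v$ below its first $d$ rows. For every $A\in\cA_x$, the first $d$ rows of $z-x-A$ are then linearly dependent modulo $v$. This gives $|\cA_x|\le[d]_qq^{nd-n+1}\le q^{nd-t}/\gamma_1$, a contradiction. Thus $a<d$, and likewise $b<d$. Consequently $[a]_q+[b]_q\le[d-1]_q+1$.

Now let $x+uv\in Y$ be at distance one from $x$. For every $A\in\cA_x$ we have $u\in\im A$ or $v\in\row A$. Fix $A_0\in\cA_x$, and let $u$ run over generators of the $[d]_q$ lines in $\im A_0$. If $u\in W$, there are at most $q^n-q^{n-1}-1$ choices for $v$, because $x+uv$ is invertible. If $u\notin W$, then $u\notin\im A$ for some $A\in\cA_x$, and there are at most $q^d-1$ choices for $v$. The same count applies to the lines in $\row A_0$. The total is at most
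\[
\left([a]_q+[b]_q\right)(q^n-q^{n-1}-1)+\left(2[d]_q-[a]_q-[b]_q\right)(q^d-1),
\]
which is non-decreasing in $[a]_q+[b]_q$. The lemma follows.
\end{proof}

\begin{theorem}\label{thm:large-t}
Suppose that $q\ge3$ and $t>d\ge2$, or that $q=2$, $d\ge6$ and $t\ge9$. Then every $t$-intersecting set $Y\subset G$ with $|Y|\ge M_{n,t}$ is a $t$-star.
\end{theorem}
\begin{proof}
Suppose that $Y$ is not contained in a $t$-star. Let $Y'$ be the set of $x\in Y$ with $|\cA_x|>q^{nd-t}/\gamma_{d-1}$. The set $Y\setminus Y'$ has $a_d\le q^{nd-t}/\gamma_{d-1}$, and by Lemma~\ref{lem:neighbours} the set $Y'$ has $\alpha_1\le D$. Applying Proposition~\ref{prop:distance} to each of these sets that is non-empty, we get
\begin{equation}\label{eq:total}
q^{-nd}|Y|\le\frac{\tau^t}{\gamma_{d-1}}+2\nu+(1-\nu)\alpha,
\end{equation}
where
\[
\alpha=\frac{3-2\tau+2\tau^{t-1}}{q+2}\quad(d=2),\qquad\alpha=\tau(1-\tau)+\frac{1+(1-\tau)^2}{[d]_q}+2\tau^t+\frac{\tau^{2d-1}}{\gamma^2}\quad(d\ge3).
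\]
It remains to check that the right-hand side of \eqref{eq:total} is less than $\gamma_d$.
\begin{itemize}
\item If $(q,d,t)=(3,2,3)$, it is $\frac1{18}+\frac8{243}+\frac{239}{243}\cdot\frac{23}{45}<\frac{144}{243}=\gamma_2$.
\item In the other cases with $d=2$ we have $\alpha\le\frac12$, so it is at most $\frac1{18}+\frac8{243}+\frac12<\frac{144}{243}\le\gamma_2$.
\item If $q\ge3$ and $d\ge3$, it is at most $\frac29+\frac2{13}+\frac{5.8}{81}+\frac{3.2}{243}<0.47<\gamma$.
\item If $q=2$, it is at most $\frac14+\frac{1.25}{2^d-1}+\frac{7.5}{512}+12.1\cdot2^{1-2d}$. For $d=6$ this is less than $0.291$, while $\gamma_6>0.293$. For $d\ge7$ it is less than $0.277<\gamma$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of the main theorems}\label{subsec:conclusion}
The case $d=0$ is trivial. Let $d=1$ and $x\in Y$. Any two of the rank one matrices $y-x$, for $y\in Y\setminus\{x\}$, have the same image or the same kernel. So all have the same image or all have the same kernel, and $Y$ lies in a star.

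For $q\ge3$ and $d\ge2$, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:small-t} if $t\le d$ and from Theorem~\ref{thm:large-t} if $t>d$.

Let $q=2$. The same two theorems cover all cases with $d\ge8$. If $n\ge51$, then Theorem~\ref{thm:large-t} covers $d\in\{6,7\}$ and Theorem~\ref{thm:binary} covers $3\le d\le5$. Finally, the number of transvections in $G$ is $(2^n-1)(2^{n-1}-1)$, which exceeds $M_{n,n-2}=3\cdot2^{2n-3}$ for $n\ge4$. So Theorem~\ref{thm:main-two}(2) follows from the case $d=2$ of Theorem~\ref{thm:binary}.\qed

\appendix

\section{Small distances over the field with two elements}\label{sec:binary}
In this appendix we treat $q=2$ with $t$ large compared to $d$. The first step, passing to a subfamily in which no new vector is popular, is borrowed from the spread approximation method~\cite{KZ}.

\begin{theorem}\label{thm:binary}
Let $q=2$, $d\ge2$ and $t\ge(d+1)(d+2)+4$. Let $Y\subset G$ be $t$-intersecting with $|Y|\ge M_{n,t}$. Then either $Y$ is a $t$-star, or $d=2$ and $Y\subset\{g\mid\rk(g-z)\le1\}$ for some $z\in G$.
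\end{theorem}
\begin{proof}
We have $|Y|>0.288\cdot2^{nd}$. By Proposition~\ref{prop:distance}(1), some $x\in Y$ has $|\cA_x|\ge2^{nd-2}$. Start with $\cA=\cA_x$ and with zero spaces $W$ and $W'$ of columns and of rows. If a column $u\notin W$ lies in $\im A$ for at least a proportion $2^{-d-2}$ of the $A\in\cA$, adjoin $u$ to $W$ and keep only those $A$. Do the same with rows and $W'$, and repeat as long as possible. After $d+1$ steps we would have $|\cA|\ge2^{nd-2-(d+1)(d+2)}\ge4\cdot2^{nd-t}$, contrary to \eqref{eq:count}. So the process stops with $a+b\le d$, where $a=\dim W$ and $b=\dim W'$.

Let $Z\in Y-x$. Call $A\in\cA$ \emph{transversal} to $Z$ if
\[
\im A\cap(W+\im Z)=W\qquad\text{and}\qquad\row A\cap(W'+\row Z)=W'.
\]
If $A$ is not transversal to $Z$, then $\im A$ meets $\im Z\setminus W$ or $\row A$ meets $\row Z\setminus W'$. The proportion of such $A$ is at most $2(2^d-1)2^{-d-2}<\frac12$.

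Let the columns of $U$ be a basis of $W$, and let the rows of $V$ be a basis of $W'$. For $A\in\cA$ extend these to bases $\tilde U$ of $\im A$ and $\tilde V$ of $\row A$. Write $A=\tilde U\tilde Q^{-1}\tilde V$ with $\tilde Q\in G_d$, and let $Q_A$ be the upper left $b\times a$ block of $\tilde Q$. If $A$ is transversal to $Z$, then
\[
d+\rk(Z-A)=\rk\begin{pmatrix}Z&\tilde U\\ \tilde V&\tilde Q\end{pmatrix}=(d-a)+(d-b)+\rk\begin{pmatrix}Z&U\\ V&Q_A\end{pmatrix}.
\]
Here the first equality is the Schur complement formula. The second follows from transversality, by deleting the last $d-a$ columns and then the last $d-b$ rows. As $\rk(Z-A)\le d$, we obtain
\begin{equation}\label{eq:bordered}
\rk\begin{pmatrix}Z&U\\ V&Q_A\end{pmatrix}\le a+b.
\end{equation}
If $Z\in\cA$, the left-hand side equals $d+\rk(Q_A-Q_Z)$. Hence $a+b=d$ and $Q_A=Q_Z$. Any two elements of $\cA$ have a common transversal, so $Q=Q_A$ does not depend on $A$. Thus \eqref{eq:bordered} holds with this $Q$ for every $Z\in Y-x$.

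Let $r=\rk Q\le\min(a,b)$. After changing the bases of $W$ and $W'$, we may assume that $Q$ has $I_r$ in its upper left corner and zeros elsewhere. Let $U'$ consist of the first $r$ columns of $U$ and $U''$ of the others, and split the rows of $V$ into $V'$ and $V''$ in the same way. Put $z=x+U'V'$. Taking the Schur complement of $I_r$ in \eqref{eq:bordered}, we find that $Y$ is contained in
\[
\cF=\left\{g\in\Mat_n(\F)\mid\text{the map }\ker V''\to\F^n/\im U''\text{ induced by $g-z$ has rank}\le r\right\}.
\]
The induced map is an $(n-a+r)\times(n-b+r)$ matrix. Choosing first an $r$-dimensional space that contains its image, we get $|\cF|\le2^{nd-ab}/\gamma_r$.

If $ab=0$, then $\cF\cap G$ is a $t$-star and we are done. If $a,b\ge2$, then $|\cF|<2^{nd-2}$, which is impossible. So $\min(a,b)=1$ and $|\cF|\le2^{nd+r+1-d}$. Since $|Y|>2^{nd-2}$, the pair $(d,r)$ is one of $(2,0)$, $(3,1)$ and $(2,1)$.

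In the first two cases $|\cF|\le2^{nd-1}$, and one of $U''$ and $V''$ is non-empty. So $\cF$ is a union of cosets of the space of matrices $uv$ with $u$ fixed, or of the space of such matrices with $v$ fixed. At most half of the elements of such a coset are invertible. This gives $|Y|\le2^{nd-2}$, a contradiction.

In the last case $\cF=\{g\mid\rk(g-z)\le1\}$. If $z$ were singular, then $z+uv$ could be invertible only for $\rk z=n-1$, $u\notin\im z$ and $v\notin\row z$. Again we would have $|Y|\le2^{2n-2}$. Therefore $z\in G$.
\end{proof}

\end{document}
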